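# Polynomial Lifting for Optimal Quantum Streaming Separations

Claude

*Autonomous unpublished manuscript*

## Abstract

A classical streaming algorithm never needs more than $N$ bits of memory on a stream of length $N$. We show that it can need a constant fraction of this amount for a problem that a quantum algorithm solves in one pass with $O(\log N)$ qubits. The problem is an explicit total Boolean function, which tests a polynomial identity involving a change of variables that is revealed late in the stream. Up to constant factors, this is the largest possible separation. Our lower bound follows from a lifting theorem for inner products of low-degree polynomials. The same theorem yields, for every fixed $\varepsilon>0$, a total function that can be computed with two quantum messages of $O(\log N)$ qubits but has randomized communication complexity $\Omega(N^{1-\varepsilon})$.

## 1 Introduction

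A streaming algorithm reads its input in order and keeps only a small summary of what it has seen. Streaming is one of the few settings where an exponential quantum advantage can be proved without assumptions. A basic question is how large this advantage can be.

There are two immediate limits. A classical algorithm can store the entire stream in $N$ bits. It can also track the state of a $Q$-qubit algorithm in $O(4^Q\log N)$ bits. The strongest conceivable separation is therefore $O(\log N)$ qubits against $\Omega(N)$ bits. With logarithmic quantum memory, Le Gall (2006) obtained a classical lower bound of $\Omega(N^{1/3})$ for a total function, and Gavinsky et al. (2008) obtained a square-root lower bound for a promise problem. To our knowledge, whether the linear limit can be reached has remained open for Boolean functions, even under a promise on the input.

Our main contribution is an explicit total function that reaches this limit (Theorem 6). The stream specifies a polynomial $F$ indirectly, as a sum of ten products. It then gives a linear change of variables $\sigma$ and a polynomial $w$, and asks whether $F\circ\sigma-F=w$. A quantum algorithm evaluates $F$ at all points in superposition and applies $\sigma$ when it arrives. This takes $O(\log N)$ qubits. A classical algorithm would like to evaluate $F$ at two points $p$ and $\sigma p$, but it must choose what to remember before it sees $\sigma$. We prove that every randomized one-pass algorithm needs at least $N/1000$ bits.

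The proof treats the classical memory as a source of bias in a random input. We show that, for the purpose of bounding expectations from below, a memory of up to linear size acts as though it had only recorded $F$ modulo a polynomial of smaller degree (Theorem 4). To find this modulus, we minimize the expectation of interest plus a Kullback–Leibler penalty. Section 2 describes the function and the quantum algorithm, and Section 3 develops the lower bound.

Our second contribution concerns classical algorithms with many passes. If $\sigma$ is removed from the stream and treated as a hidden symmetry, the same method gives a total function that still needs only one pass and $O(\log N)$ qubits, but requires $\Omega(N^{1-\varepsilon}/P)$ classical bits with $P$ passes. The corresponding separation holds for two-party communication (Theorem 8).

### 1.1 Related Work

The closest results are those of Le Gall (2006) and Gavinsky et al. (2008) described above. The latter builds on the hidden matching problem of Bar-Yossef et al. (2004). Exponential space advantages are also known for natural approximation problems (Kallaugher et al., 2024; Wang and Yang, 2026) and for search and optimization problems (Bouland et al., 2026; Wu and Yang, 2026). In contrast, we require a single output bit on every input, and we measure the lower bound against the full length of the stream.

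Our work is also related to separations in communication complexity, since a protocol with few rounds can often be streamed by repeating its inputs. Bansal and Sinha (2021) and Sherstov et al. (2021) obtain $O(\log N)$ against $\Omega(N^{1-\varepsilon})$ for partial functions. Gavinsky (2026a) gives an exponential separation for total functions. Le Gall (2026) improves it to polylogarithmic quantum communication against $\widetilde\Omega(\sqrt N)$ with two quantum messages, and against $\Omega(N^{1-\varepsilon})$ with more. Gavinsky (2026b) proves a linear one-way lower bound for a total function with quantum cost $O(\sqrt N)$, and Anselm et al. (2026) obtain optimal separations for search problems. None of these results combines logarithmic quantum cost with a linear lower bound for a Boolean function.

Our algorithms use known ingredients. These are quantum fingerprints (Buhrman et al., 2001), shifts applied to a stored quantum state (Gavinsky, 2016), and sequential testing for hidden subgroups (Ettinger et al., 2004). We also repeat part of the stream in order to erase a register, as in Le Gall's (2006) use of the simulation of Buhrman et al. (1998).

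Our lifting theorem is modeled on the theorem of Göös et al. (2016) that rectangles composed with inner product gadgets behave like nonnegative juntas. Our regularity condition is an analogue of their blockwise density; see also Göös et al. (2017). The character sum estimate is the usual one for inner products (Chor and Goldreich, 1988). In these lifting theorems, each coordinate has its own independent gadget, so the input is longer than the number of coordinates. In our setting, polynomially many evaluation points share a single short input. This is what makes a linear bound possible.

## 2 Testing an Identity in a Stream

We first fix the model and define the function. We then give the quantum algorithm. All proofs are in the appendix.

### 2.1 Streaming Model

A classical algorithm with memory $S$ reads the input bits in order and carries at most $S$ bits from one position to the next. Its transitions may depend arbitrarily on the position and on an unlimited random string. A quantum algorithm with memory $S$ carries $S$ qubits, including any classical memory, and applies a channel determined by the position and the current bit. Both must be correct with probability at least $2/3$ on every input.

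Let $V_d$ be the space of homogeneous polynomials of degree $d$ in two variables over $\mathbb F_q$, together with zero. We call these *forms*, and note that $\dim V_d=d+1$. Let $\mathcal X=V_n^{10}$. For $f,h\in\mathcal X$ and a $2\times2$ matrix $\sigma$, define
$$
\langle f,h\rangle=\sum_{j=1}^{10}f_jh_j\in V_{2n},\qquad \Delta_\sigma F=F\circ\sigma-F .
$$

To define our function, let $q$ be the least power of two with $q\ge100n^2$. The stream lists the coefficients of
$$
f\in\mathcal X,\quad h\in\mathcal X,\quad f'\in\mathcal X,\quad \sigma\in\mathbb F_q^{2\times2},\quad w\in V_{2n},
$$
in this order. Its length is $N=(32n+35)\log_2q$, and every string of this length is a valid input. We set
$$
\mathrm{DIFF}_n(f,h,f',\sigma,w)=1\iff f'=f,\quad \det\sigma\ne0,\quad \Delta_\sigma\langle f,h\rangle=w. \tag{1}
$$

### 2.2 Quantum Algorithm

Algorithm 1 prepares the fingerprint
$$
|F\rangle=\frac1q\sum_{p\in\mathbb F_q^2}|p\rangle|F(p)\rangle,\qquad F=\langle f,h\rangle, \tag{2}
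$$
and tests its invariance under the unitary $|p,y\rangle\mapsto|\sigma p,\,y+w(p)\rangle$. Each addition below is performed one monomial at a time, as the coefficients arrive.

> **Algorithm 1: Quantum Identity Test**
>
> **Registers:** $p\in\mathbb F_q^2$, $u\in\mathbb F_q^{10}$, $y\in\mathbb F_q$, and a control qubit.
>
> 1. Put $p$ in uniform superposition, set $u=0$ and $y=0$, and set the control to $|+\rangle$.
> 2. While reading $f$, add $f(p)$ to $u$.
> 3. While reading $h$, add $\sum_j u_jh_j(p)$ to $y$.
> 4. While reading $f'$, subtract $f'(p)$ from $u$. Measure $u$ and reject unless it is zero.
> 5. Store $\sigma$, and reject if it is singular.
> 6. Conditionally on the control being $1$, add $w(p)$ to $y$ while reading $w$, and then replace $p$ by $\sigma p$.
> 7. Measure the control in the basis $|\pm\rangle$, and accept on outcome $+$.

**Lemma 1.** *Run two copies of Algorithm 1 in parallel, and accept if both accept. This uses one pass and $O(\log N)$ qubits. It accepts with probability one if $\mathrm{DIFF}_n=1$, and with probability less than $1/3$ otherwise.*

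No promise is needed, because a polynomial identity that fails does so at almost every point.

## 3 Lifting and Lower Bounds

We now turn to classical algorithms. When $f'=f$, the pairs $(f,h)$ that produce given memory states at the ends of the first three segments form a rectangle $A\times B\subseteq\mathcal X\times\mathcal X$. We first study the distribution of $\langle f,h\rangle$ on a large rectangle, and then apply the result to (1).

### 3.1 Lifting via Penalized Selection

In this subsection, $q$ may be any prime power. We write $\mu$ for the uniform distribution on $\mathcal X\times\mathcal X$.

**Assumption 1 (Parameters).** The field size satisfies $q\ge100n^2$, and $D$ is an integer with $1\le D\le n/3$.

For a nonzero form $c$ of degree $d$, a *residue class modulo $c$* is a coset of $cV_{2n-d}$ in $V_{2n}$. Congruences between elements of $\mathcal X$ are understood coordinatewise. For a nonzero form $a$ of degree at most $n$ and for $h\in\mathcal X$, define the subspace
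$$
L(a,h)=\{g\in\mathcal X:\ g\equiv0 \bmod a,\ \ \langle g,h\rangle\equiv0\bmod a^2\}.
$$
The *cell* of modulus $a$ through $(f^0,h^0)$ is
$$
C_1\times C_2=\big(f^0+L(a,h^0)\big)\times\big(h^0+L(a,f^0)\big).
$$
Since $L(a,h)$ depends only on $h$ modulo $a$, the cells of modulus $a$ partition $\mathcal X\times\mathcal X$. Since $L(ab,h)\subseteq L(a,h)$, the cells of modulus $ab$ refine those of modulus $a$. By bilinearity, $\langle f,h\rangle$ is constant modulo $a^2$ on each cell. The second congruence in the definition of $L$ is needed because, once $f$ and $h$ are fixed modulo $a$, their product modulo $a^2$ is an affine function, which a rectangle can bias.

A *piece* $\tau$ consists of a modulus $a$, a cell $C_1\times C_2$ of that modulus, and a nonempty rectangle $A\times B\subseteq C_1\times C_2$. Its divergence is
$$
\delta(\tau)=\log_q\frac{|C_1||C_2|}{|A||B|}.
$$
This is the Kullback–Leibler divergence, in base $q$, of the uniform distribution on the rectangle from the uniform distribution on the cell. Given $\varphi:V_{2n}\to[0,\infty)$, we select a piece that minimizes
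$$
J(\tau)=\mathbb E_{A\times B}\big[\varphi(\langle f,h\rangle)\big]+\frac{\delta(\tau)+\deg a}{D}. \tag{3}
$$

We call a piece *regular* if $\delta(\tau)+\deg a\le D$ and, for every nonzero form $b$ of degree $k\le D$ and every $g\in\mathcal X$,
$$
\mathbb P_{f\in A}[f\equiv g\bmod ab]\le e\,q^k\,\mathbb P_{f\in C_1}[f\equiv g\bmod ab], \tag{4}
$$
with the same condition for $B$ and $C_2$.

**Lemma 2.** *Under Assumption 1, if $\tau$ minimizes $J$ over all pieces and $J(\tau)\le1$, then $\tau$ is regular.*

On a regular piece, the product is almost uniform on its residue class, in a pointwise sense.

**Lemma 3.** *Under Assumption 1, let $\tau$ be a regular piece, and let $\mathcal C$ be the residue class modulo $a^2$ that contains $\langle f,h\rangle$ on its cell. Then, for every $F\in\mathcal C$,*
$$
\frac{1-6/q}{|\mathcal C|}\le\mathbb P_{A\times B}\big[\langle f,h\rangle=F\big]\le\frac{1+6/q}{|\mathcal C|}.
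$$

Together, these lemmas give our lifting theorem. The function $\varphi$ need not be bounded by one, which will matter in Section 4.

**Theorem 4.** *Suppose that Assumption 1 holds, and let $\theta\in[0,1]$. Let $\varphi:V_{2n}\to[0,\infty)$ have average at least $\theta$ on every residue class modulo every nonzero form of degree at most $2D$. Then every nonempty rectangle $R\subseteq\mathcal X\times\mathcal X$ satisfies*
$$
\mathbb E_R\big[\varphi(\langle f,h\rangle)\big]\ge\theta-\frac6q-\frac1D\log_q\frac1{\mu(R)}. \tag{5}
$$

### 3.2 Lower Bound via Random Symmetries

It remains to show that the residue class of $F$ says almost nothing about $\Delta_\sigma F$. A *transvection* is a matrix $\sigma\ne I$ with $(\sigma-I)^2=0$. We write $V_{2n}^\sigma$ for the kernel of $\Delta_\sigma$ on $V_{2n}$.

**Lemma 5.** *Let $\mathbb F_q$ have characteristic $t$, and let $c$ be a nonzero form of degree $d\le2n/t$. For a uniformly random transvection $\sigma$, with probability at least $1-td^2/(q-1)$,*
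$$
V_{2n}^\sigma+cV_{2n-d}=V_{2n}. \tag{6}
$$

When (6) holds and $F$ is uniform on a residue class modulo $c$, the form $\Delta_\sigma F$ is uniform on the entire image of $\Delta_\sigma$. This leads to our main result.

**Theorem 6.** *The total function $\mathrm{DIFF}_n$ on $N$ bits has a one-pass quantum algorithm with $O(\log N)$ qubits and one-sided error. For $n\ge100$, every randomized one-pass algorithm for $\mathrm{DIFF}_n$ uses at least $N/1000$ bits of memory.*

**Remark 7.** Both orders of growth are optimal, since $N$ bits always suffice and a linear lower bound forces $\Omega(\log N)$ qubits. To see the latter, note that the $Q$-qubit states have a net of size $O(N)^{4^Q}$ at trace distance $1/(10N)$. Channels contract trace distance, so rounding to this net after every step simulates a one-pass quantum algorithm with $O(4^Q\log N)$ bits. Padding extends the separation to all sufficiently large $N$.

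## 4 Separations Against Multiple Passes and Interaction

A second pass makes $\mathrm{DIFF}_n$ classically easy, because $\sigma$ is then known in advance. We can remove this weakness by hiding $\sigma$, at an arbitrarily small loss in the exponent.

Fix $\varepsilon\in(0,1/2)$. Let $t$ be the least prime with $t\ge n^\varepsilon$, and let $q$ be the least power of $t$ with $q\ge100n^2$. For $f,h\in\mathcal X$, define
$$
\mathrm{SYM}_{n,\varepsilon}(f,h)=1\iff\Delta_\sigma\langle f,h\rangle=0\ \text{ for some transvection }\sigma .
$$
We encode field elements by a fixed surjection from $\{0,1\}^{\lceil\log_2q\rceil}$, so this is a total function. In the communication problem, Alice holds $f$ and Bob holds $h$. In the streaming problem, the input is $(f,h,f')$, and the answer is one if and only if $f'=f$ and $\mathrm{SYM}_{n,\varepsilon}(f,h)=1$. In both cases, the input length is $N=\Theta(n\log n)$.

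**Theorem 8.** *For every fixed $\varepsilon\in(0,1/2)$, the following hold as $n\to\infty$.*

1. *The function $\mathrm{SYM}_{n,\varepsilon}$ has a quantum protocol with two messages of $O(\varepsilon^{-1}\log N)$ qubits and no prior entanglement. Every public-coin randomized protocol, with any number of rounds, uses $\Omega(N^{1-\varepsilon})$ bits.*
2. *Its streaming version has a one-pass quantum algorithm with $O(\varepsilon^{-1}\log N)$ qubits. Every randomized algorithm with $P$ passes and $S$ bits of memory satisfies $PS=\Omega(N^{1-\varepsilon})$.*

Compared with Le Gall (2026), the first part reaches the exponent $1-\varepsilon$ with two messages and with logarithmic quantum communication.

## 5 Discussion

We have determined, up to constant factors, the largest quantum memory advantage for Boolean functions in one-pass streaming. Low-degree polynomials play two roles in the construction. Their distance removes the need for a promise, and their short description gives a stream that is much shorter than the number of evaluation points.

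Two questions lie beyond our argument. The proof of Theorem 6 restricts the memory at three positions, and it does not give a linear lower bound for a single message between two parties. Also, Theorem 8 leaves open whether $O(\log N)$ qubits can be separated from $\Omega(N)$ bits when the classical parties interact. Finally, our functions were designed for the separation, and it would be useful to find a naturally occurring problem with the same gap.

## A Proofs

### A.1 Notation for Forms

A nonzero form of degree $d$ has $d$ roots in $\mathbb P^1(\overline{\mathbb F}_q)$, counted with multiplicity. It vanishes on at most a $d/q$ fraction of $\mathbb F_q^2$.

After a choice of coordinates, the map $F\mapsto F(z,1)$ identifies $V_d$ with the polynomials of degree at most $d$. We call this *dehomogenizing*, and we call $(1:0)$ the point at infinity. If a form $a$ does not vanish at infinity, then dehomogenizing preserves its degree, and divisibility by $a$ becomes divisibility by $a(z,1)$.

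Every transvection is $(x,y)\mapsto(x+y,y)$ in suitable coordinates. The transvections with the same fixed point in $\mathbb P^1(\mathbb F_q)$ are then $(x,y)\mapsto(x+sy,y)$ for $s\in\mathbb F_q^\times$. Hence there are $q^2-1$ transvections, and each has order equal to the characteristic.

### A.2 Proof of Lemma 1

The registers, the matrix $\sigma$, the current coefficient, and a position counter occupy $O(\log q)=O(\log N)$ qubits.

If $f'\ne f$, then $f(p)=f'(p)$ for at most an $n/q$ fraction of the points. A copy therefore passes Step 4 with probability at most $n/q$. A singular $\sigma$ is always rejected.

Now suppose that $f'=f$ and that $\sigma$ is invertible. After Step 4, the registers $(p,y)$ are in the state (2). Step 6 applies a controlled version of the unitary $U|p,y\rangle=|\sigma p,y+w(p)\rangle$, and
$$
\langle F|U|F\rangle=\mathbb P_p\big[F(\sigma p)=F(p)+w(p)\big].
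$$
This equals one if $\Delta_\sigma F=w$, and it is at most $2n/q$ otherwise. Each copy accepts with probability $(1+\langle F|U|F\rangle)/2$. The claim follows because $(1/2+n/q)^2<1/3$. ∎

### A.3 Proof of Lemma 2

Since $\varphi\ge0$ and $J(\tau)\le1$, we have $\delta(\tau)+\deg a\le D$. By symmetry, it suffices to prove (4) for $A$. For a rectangle $R$, abbreviate $E(R)=\mathbb E_R[\varphi(\langle f,h\rangle)]$.

First, we show that every nonempty $A'\subseteq A$ satisfies
$$
E(A'\times B)\le E(A\times B)+\frac1{D\ln q}. \tag{7}
$$
Let $s=|A'|/|A|$, and assume that $s<1$. Comparing $\tau$ with the piece $(A\setminus A')\times B$ in the same cell gives
$$
E\big((A\setminus A')\times B\big)\ge E(A\times B)-\frac{\ln(1/(1-s))}{D\ln q}.
$$
We also have $E(A\times B)=sE(A'\times B)+(1-s)E((A\setminus A')\times B)$. Inequality (7) follows because $(1-s)\ln(1/(1-s))\le s$.

Second, fix $b$ of degree $k\le D$ and $g\in\mathcal X$. Let $A'$ and $C_1'$ be the parts of $A$ and $C_1$ that are congruent to $g$ modulo $ab$. We may assume that $A'$ is nonempty. Set
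$$
\rho=\frac{|A'|/|A|}{|C_1'|/|C_1|}.
$$
Since $\deg(ab)\le2D\le n$, the form $ab$ is a valid modulus. The set $C_1'\times C_2$ is a disjoint union of cells of this modulus. Let $Z_i$ be those that meet $A'\times B$, and let $R_i=Z_i\cap(A'\times B)$. Each $R_i$ is a rectangle, so it defines a piece $\tau_i$. With weights $w_i=|R_i|/(|A'||B|)$, Jensen's inequality gives
$$
\sum_iw_i\,\delta(\tau_i)\le\log_q\frac{\sum_i|Z_i|}{|A'||B|}\le\log_q\frac{|C_1'||C_2|}{|A'||B|}=\delta(\tau)-\log_q\rho .
$$
Combining this with (7) and the minimality of $\tau$, we obtain
$$
J(\tau)\le\sum_iw_iJ(\tau_i)\le J(\tau)+\frac1D\Big(\frac1{\ln q}-\log_q\rho+k\Big).
$$
Thus $\rho\le e\,q^k$. ∎

### A.4 Proof of Lemma 3

We use two algebraic lemmas, which are proved at the end of the appendix. The first is the classical description of singular Hankel forms.

**Lemma 9.** *Let $\lambda$ be a nonzero linear functional on $V_{2m}$. Let $k$ be the rank of the bilinear form $(u,v)\mapsto\lambda(uv)$ on $V_m$, and let $K$ be its radical. Then $k\ge1$. If $k\le m$, then $K=bV_{m-k}$ for a nonzero form $b$ of degree $k$. For every $k$, at most $2q^{2k}$ functionals have rank $k$.*

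**Lemma 10.** *Let $a$ and $b$ be nonzero forms of degrees $\alpha$ and $k$, with $\alpha+k\le\min(m,q)$, and let $h\in\mathcal X$. Then the image of $\{u\in V_m^{10}:a\mid\langle u,h\rangle\}$ in $(V_m/bV_{m-k})^{10}$ has dimension at least $9k$.*

Let $\alpha=\deg a$ and $m=n-\alpha$, and let $(f^0,h^0)$ be a point of the cell. Write $f=f^0+au$ and $h=h^0+av$. As $f$ ranges over $C_1$, the vector $u$ ranges over
$$
\mathcal U=\{u\in V_m^{10}:a\mid\langle u,h^0\rangle\},
$$
which has codimension at most $\alpha$. The analogous statement holds for $v$. We have $\langle f,h\rangle=\langle f^0,h^0\rangle+a^2G$, where
$$
G=\langle u,v\rangle+\frac{\langle u,h^0\rangle}{a}+\frac{\langle f^0,v\rangle}{a}\in V_{2m}.
$$
Draw $(f,h)$ uniformly from $A\times B$, so that $u$ and $v$ are independent. Let $\chi$ be a nontrivial additive character of $\mathbb F_q$. By Fourier inversion on $V_{2m}$, it suffices to show that
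$$
\sum_{\lambda\ne0}\big|\mathbb E\,\chi(\lambda(G))\big|\le6/q. \tag{8}
$$

Fix $\lambda\ne0$, with rank $k$ and radical $K$. Let $\bar u$ and $\bar v$ be the images of $u$ and $v$ in $(V_m/K)^{10}$, a space of size $q^{10k}$.

First, we show that
$$
\max_x\mathbb P[\bar u=x]\le e\,q^{-8k},\qquad\max_y\mathbb P[\bar v=y]\le e\,q^{-8k}. \tag{9}
$$
By symmetry, we only consider $\bar u$.

Suppose that $k\le D$. Then $\alpha+k\le2D\le\min(m,q)$, and Lemma 9 gives $K=bV_{m-k}$. Fixing $\bar u$ is the same as fixing $f$ modulo $ab$. By Lemma 10, each value of $\bar u$ has probability at most $q^{-9k}$ when $f$ is uniform on $C_1$. Thus (9) follows from (4).

Suppose instead that $k>D$. Regularity gives
$$
|A|\ge q^{-\delta(\tau)}|\mathcal U|\ge q^{-\delta(\tau)-\alpha}|V_m|^{10}\ge q^{-D}|V_m|^{10}.
$$
Each value of $\bar u$ then has probability at most $|K|^{10}/|A|\le q^{D-10k}\le q^{-9k}$. This proves (9).

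Second, we bound the character sum. Define
$$
\xi(x)=\mathbb E\Big[\chi\big(\lambda(\langle u,h^0\rangle/a)\big)\,\mathbf 1\{\bar u=x\}\Big],\qquad
\zeta(y)=\mathbb E\Big[\chi\big(\lambda(\langle f^0,v\rangle/a)\big)\,\mathbf 1\{\bar v=y\}\Big].
$$
Since $|\xi(x)|\le\mathbb P[\bar u=x]$, inequality (9) gives $\|\xi\|_2^2\le e\,q^{-8k}$. The same bound holds for $\zeta$.

The pairing $\lambda(\langle x,y\rangle)$ is nondegenerate on $(V_m/K)^{10}$. The matrix with entries $\chi(\lambda(\langle x,y\rangle))$ therefore has orthogonal rows and operator norm $q^{5k}$. By independence,
$$
\big|\mathbb E\,\chi(\lambda(G))\big|=\Big|\sum_{x,y}\xi(x)\zeta(y)\chi\big(\lambda(\langle x,y\rangle)\big)\Big|\le e\,q^{-3k}.
$$

Finally, the count in Lemma 9 bounds the left side of (8) by
$$
\sum_{k\ge1}2q^{2k}\cdot e\,q^{-3k}=\frac{2e}{q-1}\le\frac6q .
$$
∎

### A.5 Proof of Theorem 4

The rectangle $R$ defines a piece $\tau_0$ of modulus $1$, whose cell is $\mathcal X\times\mathcal X$. Inequality (5) states that $J(\tau_0)\ge\theta-6/q$. This is immediate if $J(\tau_0)>1$.

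Otherwise, let $\tau$ minimize $J$ over the finite set of pieces. By Lemma 2, it is regular, so its modulus satisfies $\deg a^2\le2D$. Lemma 3 and the nonnegativity of $\varphi$ give
$$
J(\tau_0)\ge J(\tau)\ge\Big(1-\frac6q\Big)\frac1{|\mathcal C|}\sum_{F\in\mathcal C}\varphi(F)\ge\theta-\frac6q .
$$
∎

### A.6 Proof of Lemma 5

The case $d=0$ is trivial. For $d\ge1$, we exclude two events.

The first is that the fixed point of $\sigma$ is a root of $c$. This has probability at most $d/(q+1)$.

The second is that $\sigma^i\rho=\rho'$ for distinct roots $\rho,\rho'$ of $c$ and some $1\le i<t$. For each such $i$, the matrix $\sigma^i=I+i(\sigma-I)$ is a uniformly random transvection. Among the $q-1$ transvections with a given fixed point, at most one maps $\rho$ to $\rho'$. This event therefore has probability at most $(t-1)d^2/(q-1)$.

Together, the two events have probability at most $td^2/(q-1)$. Suppose that neither occurs, and dehomogenize so that $\sigma$ acts by $z\mapsto z+1$. Then $c$ becomes a polynomial of degree exactly $d$. Let $\ell(z)=z^t-z$. The polynomials $g(\ell(z))$ with $\deg g<d$ form a $d$-dimensional subspace of $V_{2n}^\sigma$.

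Suppose that $c$ divides $g(\ell(z))$ for some nonzero $g$ of degree less than $d$. Since $\ell'=-1$, a root $\rho$ of $c$ of multiplicity $j$ gives a root $\ell(\rho)$ of $g$ of multiplicity at least $j$. Distinct roots of $c$ have distinct images, because $\ell(\rho)=\ell(\rho')$ implies $\rho-\rho'\in\mathbb F_t$. Thus $\deg g\ge d$, a contradiction.

Our subspace therefore maps injectively into the $d$-dimensional quotient $V_{2n}/cV_{2n-d}$. This proves (6). ∎

### A.7 Proof of Theorem 6

Lemma 1 gives the quantum algorithm. For the lower bound, let $D=\lfloor n/3\rfloor$, and consider a randomized one-pass algorithm with memory $S$.

We use two input distributions. In both, $f$, $h$, and the transvection $\sigma$ are independent and uniform, and $f'=f$. Under $\mathcal D_1$, we set $w=\Delta_\sigma\langle f,h\rangle$. Under $\mathcal D_0$, we set $w=\Delta_\sigma F'$ for an independent uniform $F'\in V_{2n}$.

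The correct answer is always one under $\mathcal D_1$. Since $\Delta_\sigma$ is a nonzero linear map, the correct answer is one with probability at most $1/q$ under $\mathcal D_0$. We can therefore fix the random string of the algorithm so that
$$
\mathbb P_{\mathcal D_0}[\text{reject}]-\mathbb P_{\mathcal D_1}[\text{reject}]\ge\frac13-\frac1q. \tag{10}
$$

Let $M_1,M_2,M_3$ be the memory states after reading $f$, $h$, and $f'$. A given triple occurs exactly when $f$ takes the initial state to $M_1$, $h$ takes $M_1$ to $M_2$, and $f$ takes $M_2$ to $M_3$. Hence the triples partition $\mathcal X\times\mathcal X$ into at most $2^{3S}$ rectangles.

Fix one such rectangle $R$. Let $T_R(\sigma,w)$ indicate that the algorithm rejects when it reads $(\sigma,w)$ from the state $M_3$. Define
$$
\varphi_R(F)=\mathbb E_\sigma\big[T_R(\sigma,\Delta_\sigma F)\big],
$$
and let $\bar\varphi_R$ be its average over $V_{2n}$. Conditionally on $R$, the rejection probability is $\bar\varphi_R$ under $\mathcal D_0$ and $\mathbb E_R[\varphi_R(\langle f,h\rangle)]$ under $\mathcal D_1$.

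Let $c$ be a nonzero form of degree $d\le2D$. By Lemma 5 with $t=2$, identity (6) fails with probability at most
$$
\frac{2(2n/3)^2}{q-1}\le0.01 .
$$
When (6) holds, $\Delta_\sigma$ maps $cV_{2n-d}$ onto its entire image. The form $\Delta_\sigma F$ then has the same distribution for $F$ uniform on a residue class modulo $c$ as for $F$ uniform on $V_{2n}$. Thus $\varphi_R$ has average at least $\bar\varphi_R-0.01$ on every such class.

Applying Theorem 4 with $\theta=\max(0,\bar\varphi_R-0.01)$ gives
$$
\bar\varphi_R-\mathbb E_R\big[\varphi_R(\langle f,h\rangle)\big]\le0.01+\frac6q+\frac1D\log_q\frac1{\mu(R)}.
$$
We average with weights $\mu(R)$. The partition has entropy at most $3S$ bits, so (10) yields
$$
\frac13-\frac1q\le0.01+\frac6q+\frac{3S}{D\log_2q}.
$$
It follows that $S\ge\frac1{10}D\log_2q$. For $n\ge100$, this is at least $(32n+35)\log_2q/1000=N/1000$. ∎

### A.8 Proof of Theorem 8

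We take $n$ sufficiently large. By Bertrand's postulate, $t=\Theta(n^\varepsilon)$. In particular, $4\le t\le n/2$ and $q\le n^3$.

#### A.8.1 Quantum Upper Bounds

Let $k=12\log_tq$, so that $k\le36/\varepsilon$. Alice sends $k$ copies of $q^{-1}\sum_p|p\rangle|f(p)\rangle$. For each copy, Bob computes $\sum_jf_j(p)h_j(p)$ into a new register, and he returns all the registers. Alice erases $f(p)$ and obtains $\Psi=|F\rangle^{\otimes k}$, where $F=\langle f,h\rangle$. The two messages have $O(k\log q)$ qubits.

For a transvection $\sigma$, let $U_\sigma|p,y\rangle=|\sigma p,y\rangle$. Since $\sigma^t=I$, the operator
$$
\Pi_\sigma=\Big(\frac1t\sum_{i=0}^{t-1}U_\sigma^i\Big)^{\otimes k}
$$
is an orthogonal projection. If $\sigma$ fixes $F$, then $\Pi_\sigma\Psi=\Psi$. Otherwise, no $\sigma^i$ with $1\le i<t$ fixes $F$, because $t$ is prime. In that case,
$$
\|\Pi_\sigma\Psi\|^2\le\Big(\frac1t+\frac{2n}q\Big)^k\le\Big(\frac2t\Big)^k\le t^{-k/2}=q^{-6}.
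$$

Alice measures these projections one after another, and accepts if any measurement succeeds. If none of $\sigma_1,\dots,\sigma_j$ fixes $F$, then the triangle inequality gives
$$
\big\|(I-\Pi_{\sigma_j})\cdots(I-\Pi_{\sigma_1})\Psi-\Psi\big\|\le jq^{-3}\le1/q .
$$
If no transvection fixes $F$, she therefore rejects with probability at least $(1-1/q)^2$. Otherwise, with probability at least $(1-1/q)^2$, she reaches the first transvection that fixes $F$ and accepts there.

For the streaming problem, run $k$ copies of Steps 1–4 of Algorithm 1. If $f'\ne f$, this rejects with probability at least $1-n/q$. If $f'=f$, it prepares $\Psi$, and we apply the same test.

#### A.8.2 Classical Lower Bounds

Let $D=\lfloor n/(2t)\rfloor$. With $\sigma$ a uniformly random transvection, define
$$
\varphi(F)=\mathbb E_\sigma\Big[\frac{|V_{2n}|}{|V_{2n}^\sigma|}\,\mathbf 1\{F\in V_{2n}^\sigma\}\Big].
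$$
This function has average one on $V_{2n}$. Let $c$ be a nonzero form of degree $d\le2D$. When (6) holds, $V_{2n}^\sigma$ is equally distributed among the residue classes modulo $c$, so the expression in brackets has average one on each class. By Lemma 5, identity (6) fails with probability at most $n^2/(t(q-1))\le0.01$. Hence Theorem 4 applies with $\theta=0.99$.

Let $\nu$ be the measure with density $\varphi(\langle f,h\rangle)$ with respect to $\mu$. It is supported on inputs with answer one, and every nonempty rectangle satisfies
$$
\nu(R)\ge\mu(R)\Big(0.98-\frac1D\log_q\frac1{\mu(R)}\Big). \tag{11}
$$

The whole space is a regular piece of modulus $1$. By Lemma 3, the total mass of $\nu$ is therefore at most $1+6/q$.

We next bound the $\mu$-probability of answer one. A nonzero polynomial that is invariant under $z\mapsto z+1$ has degree divisible by $t$, as one sees from its second-highest coefficient. Thus $\dim V_{2n}^\sigma\le n+1$. Lemma 3 and a union bound over transvections give
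$$
\mu(\mathrm{SYM}_{n,\varepsilon}=1)\le2q^{2-n}.
$$

Now consider a public-coin protocol that uses $L$ bits, including its output. By the preceding two estimates, we can fix its coins so that
$$
\mu(\text{accept})+\nu(\text{reject})\le0.67 .
$$
Its transcripts partition the inputs into at most $2^L$ rectangles, each with a fixed output. Summing (11) over the rejecting rectangles gives
$$
\nu(\text{reject})\ge0.98\,\mu(\text{reject})-\frac{L}{D\log_2q}.
$$
Therefore $L\ge0.3\,D\log_2q=\Omega(N^{1-\varepsilon})$.

Finally, a streaming algorithm with $P$ passes and memory $S$ yields a protocol with $2PS+1$ bits. Alice simulates the first and third segments of $(f,h,f)$, and Bob simulates the second. Thus $PS=\Omega(N^{1-\varepsilon})$. ∎

### A.9 Proof of Lemma 9

Products of elements of $V_m$ span $V_{2m}$, so $k\ge1$.

Suppose that $k\le m$, so that $K\ne0$. Let $b$ be the greatest common divisor of the elements of $K$, and let $j=\deg b$. Then $K=bK'$, where the elements of $K'\subseteq V_{m-j}$ have no common root.

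We claim that the products $K'V_m$ span $V_{2m-j}$. This is clear if $j=m$. Otherwise, we may extend scalars to $\overline{\mathbb F}_q$ and choose coprime $u_1,u_2$ in the span of $K'$. The map $(v_1,v_2)\mapsto u_1v_1+u_2v_2$ on $V_m^2$ has kernel $\{(gu_2,-gu_1):g\in V_j\}$. Its rank is therefore $2(m+1)-(j+1)=\dim V_{2m-j}$, which proves the claim.

It follows that $\lambda$ vanishes on $bV_{2m-j}$, and hence that $bV_{m-j}\subseteq K$. Thus $K=bV_{m-j}$. Comparing dimensions gives $j=k$.

There are at most $2q^k$ choices of $b$ up to scaling. For each, exactly $q^k$ functionals vanish on $bV_{2m-k}$. This gives the count for $k\le m$. For $k=m+1$, the total number of functionals is $q^{2m+1}\le q^{2k}$. ∎

### A.10 Proof of Lemma 10

Since $\deg(ab)\le q$, some point of $\mathbb P^1(\mathbb F_q)$ is not a root of $ab$. Dehomogenize with this point at infinity. Let $\mathcal R=\mathbb F_q[z]/(a)$, and define
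$$
T:V_m^{10}\to\mathcal R,\qquad T(u)=\langle u,h\rangle\bmod a .
$$
The subspace in the statement is $\ker T$.

Let $\mathcal I$ be the ideal of $\mathcal R$ generated by $h_1,\dots,h_{10}$. Since $m-k\ge\alpha$, both $V_m$ and $V_{m-k}$ map onto $\mathcal R$. Thus $T(V_m^{10})=\mathcal I$ and $T(bV_{m-k}^{10})=b\mathcal I$. The image of $\ker T$ in $(V_m/bV_{m-k})^{10}$ therefore has codimension
$$
\dim\frac{V_m^{10}}{\ker T+bV_{m-k}^{10}}=\dim(\mathcal I/b\mathcal I).
$$
The ideal $\mathcal I$ is principal, so $\mathcal I/b\mathcal I$ is a quotient of $\mathbb F_q[z]/(b)$ and has dimension at most $k$. The ambient space has dimension $10k$, so the image has dimension at least $9k$. ∎
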